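\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Dimension-free estimates for multiplier ideal sheaves]
{Dimension-free estimates for multiplier ideal sheaves with weights of Lelong number one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this article, we remove the dimension from two basic estimates for
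plurisubharmonic weights on projective space.
We prove that for every $c>0$ the multiplier ideal of $cu$ contains a polynomial of degree at most $c$
satisfying an $L^2$ estimate whose constant depends only on $c$.
This is a dimension-free H\"ormander--Bombieri--Skoda theorem, and the degree is optimal.
We also show that every such weight is within $\varepsilon$ in $L^1$ of $\frac1m\log|P|$,
where the degree $m$ of $P$ depends only on $\varepsilon$.
Both results pass to arbitrary germs of Lelong number one at small scales.
\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be plurisubharmonic near the origin of $\C^n$, with Lelong number $\nu(u,0)$.
Nadel's multiplier ideal sheaf $\cI(u)$ \cite{Nadel} consists of the holomorphic germs $f$
with $|f|^2e^{-2u}\in L^1_{loc}$.
For small Lelong numbers it was determined by Skoda and by Guan and Zhou:

\begin{Theorem}\label{t:GZ}(\cite{Skoda,GZ})
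Assume that $\nu(u,0)\leq1$. Then $\cI(u)_0=\mathcal{O}_0$, unless $u=\log|h|+v$,
where $h$ defines a smooth hypersurface through $0$ and $v$ is plurisubharmonic with $\nu(v,0)=0$.
\end{Theorem}

For a weight of Lelong number one, this describes $\cI(cu)_0$ for $c\leq1$, and $n$ plays no role.
One may ask what remains true, independently of $n$, when $c>1$.

The model case is the class $\cH_n$ of plurisubharmonic functions $u\not\equiv-\infty$ on $\C^n$ with
$$u(\zeta z)=u(z)+\log|\zeta|\qquad(\zeta\in\C^*).$$
Every blow-up of a weight of Lelong number one belongs to $\cH_n$.
The elements of $\cH_n$ are also the potentials of the closed positive $(1,1)$-currents of mass one on $\mathbb{P}^{n-1}$.
They include $\frac1d\log|f|$ for every nonzero $f\in\cP_d$,
where $\cP_d$ denotes the space of homogeneous polynomials of degree $d$.
Let $\sigma$ be the invariant probability measure on the unit sphere $S$, and put $M(u)=\int_Su\,d\sigma$.

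The $L^2$ method of H\"ormander, Bombieri and Skoda, in the form given to it by Ohsawa--Takegoshi and Demailly,
yields the following (compare Lemmas \ref{l:OT} and \ref{l:Bergman}).

\begin{Theorem}\label{t:classical}(see \cite{Hormander,Bombieri,Skoda,OT,Demailly})
Let $u\in\cH_n$.

$(1)$ For every $c>0$ there is a homogeneous polynomial $P\neq0$ of degree at most $c$ such that
\begin{equation}\label{e:main}
\int_S|P|^2e^{-2cu}d\sigma\leq C\,e^{-2cM(u)}\int_S|P|^2d\sigma,
\end{equation}
with a constant of the form $C=C(c)\,n^c$.

$(2)$ For every $m\geq1$ there is $P\in\cP_m$ such that
$$\int_S\Big|u-\frac1m\log|P|\Big|d\sigma\leq\frac{n\log(m+1)+2}{2m}.$$
\end{Theorem}

The dimension enters because these polynomials come from extension from a point,
and in high dimension the value at one point says little about a mean.
In the simplest examples there is no such loss.
Inequality \eqref{e:main} holds with a constant independent of $n$ for $u=\log|z|$ and $P=1$,
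and also for $u=\log|z_1|$ and $P=z_1^{\lfloor c\rfloor}$.
This leads to the following

\begin{Problem}\label{p:main}
Can the constant in Theorem \ref{t:classical}$(1)$, and the degree needed for a given accuracy in
Theorem \ref{t:classical}$(2)$, be chosen independently of $n$?
\end{Problem}

When $u=\frac1d\log|f|$ and $c<\frac12$, the dimension-free inequalities of Carbery--Wright \cite{CW}
and Nazarov--Sodin--Volberg \cite{NSV} give \eqref{e:main} with $P=1$.
For $c\geq1$ the function $e^{-2cu}$ need not be integrable, and $P$ has to vanish on its non-integrability locus.
For real polynomials of \emph{bounded degree}, Kane \cite{Kane} showed that poor anticoncentration
comes from boundedly many auxiliary polynomials, and Ananyan and Hochster \cite{AH} proved an algebraic theorem in the same spirit.
The bounds in those results depend on the degree, so they do not pass to plurisubharmonic weights.

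We answer the first part of Problem \ref{p:main} by proving the following

\begin{Theorem}\label{t:main}(main theorem)
Let $c>0$ and $\theta=\lfloor c\rfloor+1-c$.
For every $n\geq1$ and every $u\in\cH_n$ there is a homogeneous polynomial $P\neq0$ of degree at most $c$
which satisfies \eqref{e:main} with
$$C=e^{A(c+1)^2}\theta^{-2c-2},$$
where $A$ is an absolute constant.
\end{Theorem}

The example $u=\log|z_1|$ shows that the degree cannot be lowered, and that $C$ must tend to infinity as $\theta\to0$.
The second part of the problem also has a positive answer.

\begin{Theorem}\label{t:approx}
For every $\varepsilon>0$ there is an integer $m_0(\varepsilon)$ with the following property.
For every $n\geq1$, every $u\in\cH_n$ and every $m\geq m_0(\varepsilon)$, there is $P\in\cP_m$ such that
$$\int_S\Big|u-\frac1m\log|P|\Big|d\sigma\leq\varepsilon.$$
\end{Theorem}

In particular, the normalized potential of a hypersurface of any degree, in any projective space,
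is $\varepsilon$-close to that of a hypersurface of degree $m_0(\varepsilon)$.

Let $\mu$ be the normalized Lebesgue measure on the unit ball $B$. For germs we obtain the following

\begin{Corollary}\label{c:local}
Let $u$ be plurisubharmonic near $0\in\C^n$ with $\nu(u,0)=1$, and put $u_r(z)=u(rz)-\int_Bu(rw)\,d\mu(w)$.
Let $c,\varepsilon>0$ and $m\geq m_0(\varepsilon)$. Then the following hold for all sufficiently small $r$.

$(1)$ There are $f\in\mathcal{O}(B)$ and a homogeneous polynomial $P$ of degree at most $c$ with
$$\int_B|P|^2d\mu=1,\qquad\int_B|f-P|^2d\mu\leq\varepsilon,\qquad\int_B|f|^2e^{-2cu_r}d\mu\leq C',$$
where $C'$ depends only on $c$.

$(2)$ There is $P'\in\cP_m$ with $\int_B|u_r-\frac1m\log|P'||\,d\mu\leq2\varepsilon$.
\end{Corollary}

How small $r$ must be depends on $u$.
The proof of Theorem \ref{t:main} is effective, while that of Theorem \ref{t:approx} uses compactness and gives no value for $m_0(\varepsilon)$.
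We do not prove that the polynomial of Theorem \ref{t:approx} can be chosen in $\cI(mu)$.

Section 2 collects the tools.
Section 3 contains the proof of the main theorem and some reformulations.
Theorem \ref{t:approx} is proved in Section 4, and Corollary \ref{c:local} in Section 5.

\section{Some preparatory results}

We work with the Gaussian measure $\gamma=\pi^{-n}e^{-|z|^2}dV$.
We write $\E$ for the integral against $\gamma$, $\|\cdot\|_p$ for the norm of $L^p(\gamma)$, and $\|\cdot\|=\|\cdot\|_2$.
When $u\in\cH_n$ and $c>0$ are given, we put
$$N(f)=\E\big[|f|^2e^{-2cu}\big].$$
Homogeneous polynomials of different degrees are orthogonal for both $\|\cdot\|^2$ and $N$.

\subsection{Polynomials in Gaussian variables}

The adjoints of $\partial_i=\partial/\partial z_i$ and $\db_i$ in $L^2(\gamma)$ are
$\partial_i^*=z_i-\db_i$ and $\db_i^*=\bar z_i-\partial_i$.
The operators $L=\sum\partial_i^*\partial_i$ and $\bar L=\sum\db_i^*\db_i$ commute.
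Let $\cW_{p,q}$ be their joint eigenspace with eigenvalues $(p,q)$.
Then $\cW_{d,0}=\cP_d$, and $\cW_d=\bigoplus_{p+q=d}\cW_{p,q}$ is the $d$-th Wiener chaos.
We write $h_d$ for the component of $h\in L^2(\gamma)$ in $\cW_d$, and $\Pi_dh=h_0+\dots+h_d$.
Thus $\Pi_d$ is the orthogonal projection onto the polynomials in $(z,\bar z)$ of degree at most $d$.
The following facts are standard (see \cite[Chapter 2]{NP}).

(G1) On polynomials in $(z,\bar z)$ of degree at most $d$, with values in any Hermitian space,
$\|\cdot\|_p$ is equivalent to $\|\cdot\|$ for $1\leq p<\infty$, with constants depending only on $d$ and $p$.
In particular $\|g\|_4\leq3^{d/2}\|g\|$.
On such polynomials, the gradient and the divergences $(g_i)\mapsto\sum\partial_i^*g_i$ and $(g_i)\mapsto\sum\db_i^*g_i$
are bounded in $L^2$ by constants depending only on $d$.

(G2) Let $X\in\cW_l$. The component of $X(\sqrt\tau\,a+\sqrt{1-\tau}\,w)$ which lies in the $i$-th chaos in $w$
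lies in the $(l-i)$-th chaos in $a$, and its squared norm is $\binom li(1-\tau)^i\tau^{l-i}\|X\|^2$.
For $i=l$ it equals $(1-\tau)^{l/2}X(w)$.
Hence $T_\rho h(z)=\E_w\,h(\rho z+\sqrt{1-\rho^2}\,w)$ acts on $\cW_l$ as multiplication by $\rho^l$.

(G3) In standard real Gaussian coordinates, each element of $\cW_d$ is $I_d(x)$ for a unique symmetric $d$-tensor $x$,
and $\|I_d(x)\|^2=d!\,|x|^2$. Its gradient is $d\,I_{d-1}(x)$, with one index left free. Moreover
$$I_d(x)I_{d'}(y)=\sum_{r\geq0}r!\binom dr\binom{d'}rI_{d+d'-2r}(x\otimes_ry),$$
where $x\otimes_ry$ is the symmetrized contraction of $r$ indices.

We also use Bombieri's inequality \cite{BBEM}: if $F$ is a homogeneous polynomial and $g$ is any holomorphic polynomial, then
\begin{equation}\label{e:Bombieri}
\|gF\|\geq\|g\|\,\|F\|.
\end{equation}

\subsection{Homogeneous weights}

By convolution over $GL_n(\C)$, each $u\in\cH_n$ is a limit, in $L^1(\sigma)$ and almost everywhere,
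of elements of $\cH_n$ which are smooth on $\C^n\setminus\{0\}$. We call such elements \emph{smooth}.

\begin{Lemma}\label{l:variance}
For $u\in\cH_n$ we have $\int_S|u-M(u)|^2d\sigma\leq\frac12$ and $\|u-\E u\|\leq1$.
\end{Lemma}

\begin{proof}
For $n=1$, $u$ is constant on $S$.
For $n=2$, the Riesz representation on $\mathbb{P}^1$ writes $u$ as a constant plus an average of functions $\log|\langle z,a\rangle|$ with $a\in S$.
Each of these has variance $\frac14$, since $|\langle z,a\rangle|^2$ is uniform on $[0,1]$. So $u$ has variance at most $\frac14$.

For $n>2$, let $z,w\in S$ be independent and uniform. Given the plane which they span, each is uniform on the unit sphere of that plane.
Hence $|u(z)-u(w)|^2$ has mean at most $(\frac12+\frac12)^2=1$. This mean is twice the variance of $u$ on $S$.

Finally, under $\gamma$ the function $\log|z|$ is independent of $z/|z|$, and its variance is $\frac14\sum_{j\geq n}j^{-2}<\frac12$.
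\end{proof}

\subsection{Two $L^2$ theorems}

\begin{Theorem}\label{t:Hormander}(\cite{Hormander}; for this form see the appendix of \cite{Blocki})
Let $\Phi$ be plurisubharmonic on a pseudoconvex domain, and let $\alpha$ be a $\db$-closed $(0,1)$-form with $L^2_{loc}$ coefficients.
Suppose that $i\bar\alpha\wedge\alpha\leq H\,i\partial\db\Phi$ with $0\leq H\in L^\infty_{loc}$.
Then there is $w$ with $\db w=\alpha$ and $\int|w|^2e^{-\Phi}dV\leq\int He^{-\Phi}dV$.
\end{Theorem}

\begin{Theorem}\label{t:Berndtsson}(\cite[Theorem 1.1]{Berndtsson})
Let $\Phi(s,z)$ be smooth and plurisubharmonic on $\C\times\C^n$, and let $\xi_s$ be a holomorphic family of
bounded functionals on the Bergman space of a ball $B_R$.
Then the logarithm of the norm of $\xi_s$, dual to $\int_{B_R}|g|^2e^{-\Phi(s,\cdot)}dV$, is subharmonic in $s$.
\end{Theorem}

\subsection{Changing the covariance}

The next two lemmas use the monotonicity argument of Berndtsson and Lempert \cite{BL}.
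For earlier uses of Berndtsson's convexity with circle-invariant weights, see \cite{CE}.

\begin{Lemma}\label{l:covariance}
Let $u\in\cH_n$, $c>0$ and $f\in\cP_k$. Let $T\in GL_n(\C)$ satisfy $\alpha\leq T^*T\leq\beta$, where $\alpha>0$. Then
$$\E\big[|f(Tz)|^2e^{-2cu(Tz)}\big]\leq\beta^k\alpha^{-c}N(f).$$
\end{Lemma}

\begin{proof}
By homogeneity and unitary invariance we may assume that $\alpha=1$ and $T=\mathrm{diag}(e^{b_i})$,
where $0\leq b_i\leq b$ and $e^{2b}=\beta$. Put $D_s=\mathrm{diag}(e^{b_is})$ for $s\in\C$.
Let $v$ be the convolution of $2cu$ with a radial mollifier, let $B_R$ be centred at $0$, and put
\begin{equation}\label{e:norms}
|g|_s^2=\int_{B_R}|g(z)|^2e^{-v(D_sz)}d\gamma.
\end{equation}
The weights are circle invariant, so $\cP_k$ is an orthogonal summand of the Bergman space, with a complement independent of $s$.
Hence Theorem \ref{t:Berndtsson} applies to functionals on $\cP_k$.

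Choose a functional $\xi$ of norm one for the norm $g\mapsto|g\circ T|_1$ on $\cP_k$, with $\xi(f)=|f\circ T|_1$.
Put $\xi_s(g)=e^{kbs}\xi(g\circ D_s^{-1})$.
Since $D_s$ is unitary for imaginary $s$, the dual norm $|\xi_s|_s$ depends only on $\mathrm{Re}\,s$. So its logarithm is convex in $\mathrm{Re}\,s$.
For $\mathrm{Re}\,s\leq0$, the coefficients of $\xi_s$ are bounded and $v\circ D_s$ is bounded on $B_R$, so $|\xi_s|_s$ is bounded.
Therefore $|\xi_s|_s$ is nondecreasing, and $|\xi|_0\leq|\xi_1|_1=e^{kb}$. This gives $|f\circ T|_1\leq e^{kb}|f|_0$.
Now let $v$ decrease to $2cu$ and let $R\to\infty$.
\end{proof}

The same argument gives the Ohsawa--Takegoshi theorem in the form we need.

\begin{Lemma}\label{l:OT}
Let $u\in\cH_n$, let $e\in S$ satisfy $u(e)>-\infty$, and let $m$ be an integer with $m+1>c>0$.
Then there is $f\in\cP_m$ with $f(e)=1$ and $N(f)\leq\Gamma(m+1-c)\exp(-2cu(e))$.
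\end{Lemma}

\begin{proof}
We may take $e=(1,0,\dots,0)$. Use the norms \eqref{e:norms} with $D_s(z_1,z')=(z_1,\exp(s)z')$, and the functional $\xi(g)=g(e)$ on $\cP_m$.
As before, $|\xi|_s$ is nondecreasing in $\mathrm{Re}\,s$. Since $v\geq2cu$,
$$|\xi|_0^{-2}\leq\lim_{s\to-\infty}|z_1^m|_s^2\leq\E\big[|z_1|^{2m}\exp(-2cu(z_1e))\big]=\Gamma(m+1-c)\exp(-2cu(e)).$$
So there is $f\in\cP_m$ with $f(e)=1$ for which $|f|_0^2$ obeys this bound.
As $v$ decreases to $2cu$ and $R\to\infty$, these polynomials stay bounded. Any limit point has the required properties, by Fatou's lemma.
\end{proof}

\begin{Corollary}\label{c:product}
Let $u\in\cH_n$ and $c>0$.

$(1)$ If $f\in\cP_k$ and $g\in\cP_l$, then $N(fg)\leq3^{k+l+c}\|g\|^2N(f)$.

$(2)$ Let $F\in\cP_k$ with $k\leq c$ and $0<N(F)<\infty$. Suppose that $h=|F|^2e^{-2cu}/N(F)$ is in $L^2(\gamma)$.
Then $\|h_l\|^2\leq9^c\,2^l$ for all $l\geq0$.
\end{Corollary}

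\begin{proof}
$(1)$ Apply Lemma \ref{l:covariance} on $\C^{2n}$ to the weight $u(x)$, the polynomial $f(x)g(y)$, and $T(x,y)=(x,x+y)$.
Here $\frac13\leq T^*T\leq3$. Then use $\E_y|g(x+y)|^2\geq|g(x)|^2$.

$(2)$ Apply the lemma to the weight $\frac12(u(x)+u(y))$, with $2c$ in place of $c$,
to the polynomial $F(x)F(y)$, and to $T(x,y)=(x,\frac12x+\frac{\sqrt3}2y)$. Here $\frac12\leq T^*T\leq\frac32$. By (G2),
$$\sum_l2^{-l}\|h_l\|^2=\E[h\cdot T_{1/2}h]\leq(3/2)^{2k}\,2^{2c}\leq9^c.\qedhere$$
\end{proof}

\subsection{Division by the coordinates}

The following is a homogeneous variant of Skoda's division theorem \cite{SkodaDiv}.

\begin{Lemma}\label{l:division}
Let $u\in\cH_n$ be smooth and $n>c$. Put $\lambda_k=\min\{N(f):f\in\cP_k,\ \|f\|=1\}$.
Then $\lambda_k\geq\frac{k-c}k\lambda_{k-1}$ for every integer $k>c$.
\end{Lemma}

\begin{proof}
Let $f\in\cP_k$, and let $X_i$ be the orthogonal projection of $\bar z_if$ onto the entire functions in $L^2(e^{-2cu}\gamma)$.
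By circle invariance, $X_i\in\cP_{k-1}$.
Theorem \ref{t:Hormander}, with $\Phi=2cu+|z|^2$ and $\alpha=f\,d\bar z_i$, gives $N(\bar z_if)\leq N(X_i)+N(f)$.
Polar coordinates give $\sum_iN(\bar z_if)=(n+k-c)N(f)$. Hence
$$\sum_iN(X_i)\geq(k-c)N(f).$$
The map $f\mapsto(X_i)$ is the adjoint, for $N$, of the map $(g_i)\mapsto\sum z_ig_i$ from $(\cP_{k-1})^n$ to $\cP_k$.
So every $f\in\cP_k$ can be written as $\sum z_ig_i$ with $\sum N(g_i)\leq N(f)/(k-c)$.
For $\|\cdot\|$, the adjoint of the same map is the gradient, whose norm on $\cP_k$ is $\sqrt k$. Therefore
$$\|f\|^2\leq k\sum\|g_i\|^2\leq\frac k{(k-c)\lambda_{k-1}}N(f).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{t:main}}

The idea is to move the centre of the Gaussian to the point $\sqrt\tau\,a$, where $a$ is random and $\tau$ depends only on $c$.
Extension from that point costs no power of $n$.
For large $n$ the translated Gaussian is almost singular with respect to $\gamma$.
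Nevertheless, Corollary \ref{c:product} shows that the translation hardly changes the moments of low degree of
$|F|^2e^{-2cu}\gamma$, and for an extremal $F$ this suffices.

\subsection{Proof of Theorem \ref{t:main}}

We first prove the Gaussian form of the theorem.

\begin{Proposition}\label{p:Gauss}
For $u\in\cH_n$ and $c>0$ there is a homogeneous polynomial $P$ of degree at most $c$ with $\|P\|=1$ and
$$N(P)\leq e^{A'(c+1)^2}\theta^{-2c-2}e^{-2c\E u},$$
where $A'$ is an absolute constant.
\end{Proposition}

\begin{proof}
Put $m=\lfloor c\rfloor$. We may assume that $n>2c$.
Indeed, we can regard $u$ as a function of further variables $w$. If $P=\sum P_\kappa(z)w^\kappa$, then
$N(P)=\sum\kappa!\,N(P_\kappa)$ and $\|P\|^2=\sum\kappa!\,\|P_\kappa\|^2$, so some $P_\kappa$ does at least as well as $P$.
By Fatou's lemma and the compactness of the unit sphere of each $\cP_k$, we may also assume that $u$ is smooth.
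Finally we normalize $\E u=0$.

\emph{Step 1: an extremal polynomial.}
Let $\lambda=\min_{k\leq m}\lambda_k$. This is the number to be bounded.
Choose $F\in\cP_k$, with $k\leq m$, such that $\|F\|=1$ and $N(F)=\lambda$, and put
$$h=|F|^2e^{-2cu}/\lambda.$$
Since $n>2c$, we have $h\in L^2(\gamma)$. Put $\delta=8^{-m}\theta$. For $m\geq1$,
$$\prod_{j=m+1}^{2m}\frac{j-c}j\geq\frac{\theta\,(m-1)!\,m!}{(2m)!}\geq\delta.$$
So Lemma \ref{l:division} gives $\lambda_j\geq\delta\lambda$ for all $j\leq2m$, and this is trivial when $m=0$.
Together with \eqref{e:Bombieri}, it shows that
\begin{equation}\label{e:lower}
\E\big[|g|^2h\big]=N(gF)/\lambda\geq\delta\|g\|^2
\end{equation}
for every holomorphic polynomial $g$ of degree at most $m$.

\emph{Step 2: a random translation.}
For $a\in\C^n$ and $0<t\leq\frac18$, put
$$h^{a,t}(w)=h(\sqrt t\,a+\sqrt{1-t}\,w),\qquad\eta(a,t)=\|\Pi_{2m}(h^{a,t}-h)\|.$$
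By (G2) and Corollary \ref{c:product}$(2)$,
\begin{equation}\label{e:eta}
\begin{split}
\E_a\,\eta(a,t)^2
&=\sum_{i=0}^{2m}\Big[\big(1-(1-t)^{i/2}\big)^2\|h_i\|^2+\sum_{l>i}\binom li(1-t)^it^{l-i}\|h_l\|^2\Big]\\
&\leq9^c\sum_{i=0}^{2m}\Big[i^2t^22^i+4^i\sum_{j\geq1}(4t)^j\Big]\leq Kt.
\end{split}
\end{equation}
Here $K=e^{A_0(c+1)}$ with an absolute constant $A_0>0$.
Let $g$ be as in \eqref{e:lower}. Then $|g|^2$ has degree at most $2m$, and $\||g|^2\|\leq3^m\|g\|^2$ by (G1). Hence
\begin{equation}\label{e:lower2}
\E\big[|g|^2h^{a,t}\big]\geq\big(\delta-3^m\eta(a,t)\big)\|g\|^2.
\end{equation}
This holds for all such $g$ at once, so $g$ may depend on $a$.

\emph{Step 3: the choice of $a$.}
Put
$$\tau=\frac{\delta^2}{320\cdot9^mK},\qquad J_a(w,\zeta)=w+\sqrt\tau\,\zeta a\quad\big((w,\zeta)\in\C^n\times\C\big).$$
Let $\Omega=\{\zeta\in\C:1\leq|\zeta|^2\leq2\}$, so that $\gamma(\Omega)>\frac15$.
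For $\zeta\in\Omega$, put $s^2=1+\tau|\zeta|^2\leq2$, $t_\zeta=\tau|\zeta|^2/s^2\leq2\tau$ and $a_\zeta=a\zeta/|\zeta|$.
Since $h$ is homogeneous of degree $2k-2c$,
\begin{equation}\label{e:rescale}
h(J_a(w,\zeta))=s^{2k-2c}\,h^{a_\zeta,t_\zeta}(w)\geq2^{-c}h^{a_\zeta,t_\zeta}(w).
\end{equation}

We claim that some $a\neq0$ satisfies the three conditions
\begin{equation}\label{e:choice}
u(a)\geq-2,\qquad\|F\circ J_a\|^2\leq8,\qquad\int_\Omega\eta(a_\zeta,t_\zeta)^2d\gamma(\zeta)\leq8K\tau.
\end{equation}
Indeed, each of them fails on a set of measure at most $\frac14$.
For the first this follows from Lemma \ref{l:variance}, and for the third from \eqref{e:eta}. For the second it follows from
$$\E_a\|F\circ J_a\|^2=\E_\zeta(1+\tau|\zeta|^2)^k\leq\sum_{j\geq0}(k\tau)^j\leq2.$$
Fix such an $a$. The set $\Omega'\subset\Omega$ on which $\eta(a_\zeta,t_\zeta)^2\leq80K\tau$ has measure at least $\frac1{10}$.
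By the choice of $\tau$, we have $3^m\eta(a_\zeta,t_\zeta)\leq\delta/2$ on $\Omega'$.

\emph{Step 4: two estimates of one integral.}
The weight $u\circ J_a$ belongs to $\cH_{n+1}$, and its value at the unit vector $(0,1)$ is $u(a)+\frac12\log\tau$.
Also $\Gamma(\theta)\leq1/\theta$.
So Lemma \ref{l:OT} gives a homogeneous polynomial $f(w,\zeta)$ of degree $m$ with $f(0,1)=1$ and
$$\E\big[|f|^2e^{-2cu\circ J_a}\big]\leq\theta^{-1}\tau^{-c}e^{4c}.$$
Consider
$$I=\E\big[|f|^2\,|F\circ J_a|^2e^{-2cu\circ J_a}\big]=\lambda\,\E\big[|f|^2\,h\circ J_a\big].$$
Corollary \ref{c:product}$(1)$ on $\C^{n+1}$, together with \eqref{e:choice}, gives
$$I\leq8\cdot3^{3c}\,\theta^{-1}\tau^{-c}e^{4c}.$$
On the other hand, for $\zeta\in\Omega'$ the polynomial $g=f(\cdot,\zeta)$ has degree at most $m$, and
$\|g\|\geq|g(0)|=|\zeta|^m\geq1$. By \eqref{e:rescale} and \eqref{e:lower2},
$$I\geq\lambda\cdot\frac1{10}\cdot2^{-c}\cdot\frac\delta2.$$
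Therefore $\lambda\leq160\,(54e^4)^c\,\theta^{-1}\delta^{-1}\tau^{-c}$.
Substituting the values of $\delta$ and $\tau$ proves the proposition, with $P=F$.
\end{proof}

It remains to pass to the sphere. Let $P\in\cP_k$ be given by Proposition \ref{p:Gauss}.
Since $N(P)<\infty$, we have $n+k>c$. Let $\psi=\Gamma'/\Gamma$.
Polar coordinates give $\E u=M(u)+\frac12\psi(n)$ and
$$\frac{\int_S|P|^2e^{-2cu}d\sigma}{\int_S|P|^2d\sigma}=\frac{\Gamma(n+k)}{\Gamma(n+k-c)}N(P)\leq e^{c\psi(n+k)}N(P),$$
where the inequality is the convexity of $\log\Gamma$.
Since $\psi(n+k)-\psi(n)\leq k\leq c$, Theorem \ref{t:main} follows with $A=A'+1$. \qed

\subsection{Reformulations of Theorem \ref{t:main}}

Let $C$ be the constant of Theorem \ref{t:main}.
Since $\sum|z_i|^2=1$ on $S$, if $P$ satisfies \eqref{e:main} then so does some $z_iP$.
So the degree can be taken to be exactly $\lfloor c\rfloor$.
Equip $\mathcal{O}(1)$ with the Fubini--Study metric, with curvature $\omega\in c_1(\mathcal{O}(1))$, and normalize $dd^c$ so that $\omega=dd^c\log|z|$.
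Then the theorem reads:

\emph{If $\varphi$ is $\omega$-plurisubharmonic on $\mathbb{P}^n$ and $\int\varphi\,\omega^n=0$, then there is
$P\in H^0(\mathbb{P}^n,\mathcal{O}(\lfloor c\rfloor)\otimes\cI(c\varphi))$ with
$\int|P|^2\omega^n=1$ and $\int|P|^2e^{-2c\varphi}\omega^n\leq C$.}

Markov's inequality turns this into a statement about sublevel sets:

\emph{For $u\in\cH_n$ there is $P\in\cP_{\lfloor c\rfloor}$ with $\int_S|P|^2d\sigma=1$ such that, for all $t,b>0$,}
$$\sigma\{u<M(u)-t,\ |P|\geq b\}\leq Cb^{-2}e^{-2ct}.$$

Thus one hypersurface of degree at most $c$ accounts for all decay slower than $e^{-2ct}$.
For $u=\frac1d\log|f|$, this is an inverse theorem for the small values of $f$ whose constants depend neither on $n$ nor on $d$.

\section{Proof of Theorem \ref{t:approx}}

We study sequences of weights in growing dimension, and show that their limits are plurisubharmonic functions
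of independent holomorphic Gaussian variables.

\subsection{Approximation in a fixed dimension}

For $u\in\cH_n$, let
$$e_m(u)=\inf_\varrho\int_S\Big|u-\frac1{2m}\log\varrho\Big|d\sigma,$$
where $\varrho$ runs over the nonzero finite sums $\sum|f_l|^2$ with $f_l\in\cP_m$.
The integrand is homogeneous of degree zero, so $\sigma$ may be replaced by $\gamma$.
The function $e_m$ is $1$-Lipschitz on $L^1(\sigma)$ and does not change when a constant is added to $u$.

\begin{Lemma}\label{l:Bergman}(see \cite{Demailly})
Let $u\in\cH_n$ and $c=m\geq1$. Let $(f_l)$ be an $N$-orthonormal basis of $\{f\in\cP_m:N(f)<\infty\}$,
and put $u^{(m)}=\frac1{2m}\log\sum|f_l|^2$. Then $u^{(m)}\geq u$, and
$$e_m(u)\leq\int_S(u^{(m)}-u)\,d\sigma\leq\frac{n\log(m+1)}{2m}.$$
\end{Lemma}

\begin{proof}
The inequality $u^{(m)}\geq u$ is Lemma \ref{l:OT}.
The integral $\int_Se^{2m(u^{(m)}-u)}d\sigma$ equals the number of the $f_l$, which is at most $(m+1)^n$. Apply Jensen's inequality.
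\end{proof}

\begin{Remark}
The functions $u^{(m)}$ do not themselves converge uniformly in $n$.
Take $u=\log\max(\sqrt n|z_1|,|z|)$, fix $m$, and let $n\to\infty$.
The polynomials in $z'=(z_2,\dots,z_n)$ contribute $b|z'|^{2m}$ to $\sum|f_l|^2$, with $b\geq\binom{n+m-2}m$.
The multiples of $z_1$ contribute a term whose integral against $e^{-2mu}\sigma$ is $O(n^{m-1})$.
So $u^{(m)}$ is asymptotically constant in measure on $S$, whereas $u$ converges in law to $\log^+|\xi|$, with $\xi$ a standard complex Gaussian.
\end{Remark}

\begin{Lemma}\label{l:reduce}
If $e_m(u)<\varepsilon$ and $m'\geq m$, then some $P\in\cP_{m'}$ satisfies
$$\int_S\Big|u-\frac1{m'}\log|P|\Big|d\sigma\leq\varepsilon+\frac{m+1}{m'}.$$
\end{Lemma}

\begin{proof}
We may assume that $M(u)=0$, so that $\int_S|u|\,d\sigma\leq1$ by Lemma \ref{l:variance}.
Choose $\varrho$ with error less than $\varepsilon$, and write $m'=qm+r$ with $0\leq r<m$.
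Then $\varrho'=\varrho^q|z|^{2r}$ is a sum $\sum|g_l|^2$ with $g_l\in\cP_{m'}$, and its error is at most $\varepsilon+m/m'$.
Let $P=\sum\xi_lg_l$, with independent standard complex Gaussians $\xi_l$.
Wherever $\varrho'>0$, the mean of $|\log|P|-\frac12\log\varrho'|$ over the $\xi_l$ is $\E|\log|\xi_1||<1$. So some choice of the $\xi_l$ works.
\end{proof}

\subsection{Limits of polynomials}

Fix integers $n_j\geq2$ and a nonprincipal ultrafilter on $\mathbb{N}$. In the rest of this section, limits in $j$ are taken along it.
Consider sequences $R=(R_j)$, where $R_j$ is a polynomial in $(z,\bar z)$ on $\C^{n_j}$, possibly vector valued.
We call $R$ \emph{bounded} if the degrees and the norms $\|R_j\|$ are bounded, and \emph{null} if moreover $\lim\|R_j\|=0$.
By (G1), the scalar bounded sequences modulo the null ones form an algebra $\cA$.
It has an expectation $\E R=\lim\E R_j$ and an inner product $\E[R\,\overline{R'}]$.
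It is the algebraic orthogonal sum of the Hilbert spaces $\cA_{p,q}$ defined by the condition $R_j\in\cW_{p,q}$.
Put $\cA_d=\bigoplus_{p+q=d}\cA_{p,q}$.

For $d\geq1$, call $X\in\cA_d$ \emph{primitive} if it is orthogonal to all products $YZ$ with $Y\in\cA_r$, $Z\in\cA_{d-r}$ and $0<r<d$.
The conjugate of a primitive element is primitive.
So are its components of each type $(p,q)$, because types add in the top component of a product.
If $X,Y_1,\dots,Y_l$ are primitive and $\Psi=\Psi(Y_1,\dots,Y_l)$ is a polynomial in the $Y_a$, we put
$$D_X\Psi=\sum_a\E[XY_a]\,\frac{\partial\Psi}{\partial Y_a}.$$

The next lemma is a form of the decomposition of Gaussian polynomials due to Kane \cite{Kane}, De--Servedio \cite{DS}
and Herry--Malicet--Poly \cite{HMP}; see also \cite{Assaad}. It rests on the contraction criterion of Nualart and Peccati \cite{NuP}.
The use of an ultraproduct follows Erman, Sam and Snowden \cite{ESS}. We include a proof.

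\begin{Lemma}\label{l:primitive}
Let $X\in\cA_{p,q}$ and $Y$ be primitive, and let $\Psi$ be a polynomial in primitive elements.

$(1)$ $\sum_i\partial_iX\,\db_iY=p\,\E[XY]$ and $\sum_i\db_iX\,\partial_iY=q\,\E[XY]$ in $\cA$.

$(2)$ If $X''$ is the matrix $(\partial_i\db_kX)$ or the matrix $(\partial_i\partial_kX)$, then $\tr\big((X''X''^*)^2\big)$ is null.
Consequently $X''$ and its transpose map bounded sequences of vectors to null ones.

$(3)$ In $\cA$ we have
$$\sum_i\partial_i^*(\Psi\,\partial_iX)=p\,(X\Psi-D_X\Psi),\qquad\sum_i\db_i^*(\Psi\,\db_iX)=q\,(X\Psi-D_X\Psi).$$

$(4)$ Real primitive elements have the joint moments of centred Gaussian variables.

$(5)$ Polynomials in primitive elements are dense in $\cA$.
\end{Lemma}

\begin{proof}
Write $X_j=I_d(x_j)$ as in (G3).
For $0<r<d$, regard $x_j$ as an operator from $r$-tensors to $(d-r)$-tensors, and let $|x_j|_r$ be its operator norm.
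The top component of $I_r(y)I_{d-r}(y')$ is $I_d(y\otimes_0y')$.
Taking for $y,y'$ the leading singular vectors of this operator, we see that primitivity gives $\lim|x_j|_r=0$.
Contracting $r$ indices of $x_j$ with any tensor $y$ produces a tensor of norm at most $|x_j|_r|y|$.

$(1)$ The sum $\sum\partial_iX\,\db_iY$ pairs the real gradients of $X$ and $Y$ through a constant matrix of norm at most one.
By (G3), its components are given by contractions of $r\geq1$ indices of the two tensors, with this matrix inserted in one index.
Such a contraction is null unless $r$ equals the degrees of both $X$ and $Y$.
So the sum is constant in $\cA$, and its mean is $\E[(LX)Y]=p\,\E[XY]$. The second identity follows by conjugation.

$(2)$ It suffices to treat the real Hessians of $\mathrm{Re}\,X$ and $\mathrm{Im}\,X$.
By (G3), the square of such a Hessian has components given by contractions of the tensor with itself in $r$ indices, where $0<r<d$.
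So its Hilbert--Schmidt norm tends to zero in $L^2$. Hence $\E\tr((X''X''^*)^2)=0$ in the limit, and (G1) gives the first claim.
The second follows from $\|X''\|_{op}^4\leq\tr((X''X''^*)^2)$ and H\"older's inequality.

$(3)$ We have $\sum\partial_i^*(\Psi\partial_iX)=\Psi\,LX-\sum\db_i\Psi\,\partial_iX$. Apply the chain rule and $(1)$.
The other identity is proved in the same way.

$(4)$ Adding the identities in $(3)$ and taking means gives $\E[X\Psi]=\E[D_X\Psi]$. This is the recursion which defines Gaussian moments.

$(5)$ We show by induction on $d$ that each element of degree at most $d$ is a limit of polynomials in primitive elements
which have degree at most $d$ in $\cA$.
The space $\cA_d$ is the closed span of its primitive elements and of the top components of the products $YZ$.
Such a component differs from $YZ$ by an element of lower degree. Multiplication is continuous in bounded degree, by (G1).
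\end{proof}

For each $d\geq1$, choose an orthonormal basis of the primitive elements of type $(d,0)$. Call its members \emph{holomorphic variables}.
For each $p\geq q\geq1$, choose an orthonormal basis of the real primitive elements of $\cA_{p,q}+\cA_{q,p}$. Call its members \emph{mixed variables}.
By Lemma \ref{l:primitive}, the holomorphic and mixed variables have the moments of independent standard complex and real Gaussians respectively,
and the Hermite polynomials in them form an orthogonal basis of the completion of $\cA$.

\subsection{Limits of weights}

The main point is that a limit of plurisubharmonic weights does not depend on the mixed variables.

\begin{Proposition}\label{p:limit}
Let $u_j\in\cH_{n_j}$ be smooth with $\E u_j=0$, and let $\varepsilon>0$.
Then there are integers $d_1,\dots,d_k\geq1$, maps $Q_j=(Q_{j,1},\dots,Q_{j,k})$ on $\C^{n_j}$ with $Q_{j,a}\in\cP_{d_a}$,
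and a plurisubharmonic function $U\in L^2(\gamma)$ on $\C^k$, such that

$(1)$ $U(\zeta^{d_1}y_1,\dots,\zeta^{d_k}y_k)\leq U(y)+\log|\zeta|$ whenever $|\zeta|\geq1$;

$(2)$ $\lim\|u_j-W(Q_j)\|_1\leq\varepsilon+\|U-W\|_1$ for every continuous function $W$ of polynomial growth on $\C^k$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the limit.}
By Lemma \ref{l:variance}, $\|u_j\|\leq1$. So there is a real element $V$ of the completion of $\cA$ with
$\langle V,R\rangle=\lim\langle u_j,R_j\rangle$ for all $R\in\cA$.
The sub-mean value inequality gives $T_\rho u_j\geq u_j+\log\rho$. Both $u_j$ and $T_\rho u_j$ have mean zero, so
$$\|u_j-\Pi_dT_\rho u_j\|_1\leq2|\log\rho|+\rho^d.$$
Also $\lim\|\Pi_dT_\rho u_j-R_j\|=\|\Pi_dT_\rho V-R\|$. Letting $d\to\infty$ and then $\rho\to1$, we obtain
\begin{equation}\label{e:transfer}
\lim\|u_j-R_j\|_1\leq\|V-R\|\qquad(R\in\cA).
\end{equation}

Let $H_j=(\partial_i\db_lu_j)\geq0$. Since $n_j\geq2$, this matrix is integrable and is the complex Hessian in the sense of distributions.
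Homogeneity gives $\sum z_i\partial_iu_j=\frac12$, that is, $\tr H_j=\frac12-Lu_j$. Hence, for every real polynomial $R_j$,
\begin{equation}\label{e:trace}
\E[R_j\tr H_j]=\tfrac12\E R_j-\langle u_j,LR_j\rangle.
\end{equation}
In particular $\E\tr H_j=\frac12$, and $\lim\E[R_j\tr H_j]=0$ when $R$ is null.
For a bounded sequence of matrices $Z=(Z_{il})$, integration by parts gives
\begin{equation}\label{e:pairing}
\lim\E\tr(H_jZ_j^*)=\Big\langle V,\sum_{i,l}\partial_i^*\db_l^*Z_{il}\Big\rangle.
\end{equation}

\emph{Step 2: the mixed variables do not occur.}
Let $X$ be primitive of type $(p,q)$ with $p,q\geq1$, and let $\Psi$ be a polynomial in primitive elements.
Take $Z_{il}=\Psi\,\partial_i\db_lX$. Since $H_j\geq0$,
$$|\E\tr(H_jZ_j^*)|\leq\E\big[\|Z_j\|_{op}\tr H_j\big]\leq\Big(\E\big[\tr\big((Z_jZ_j^*)^2\big)\tr H_j\big]\Big)^{1/4}.$$
This tends to zero, by Lemma \ref{l:primitive}$(2)$ and \eqref{e:trace}. On the other hand,
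$$\sum_l\db_l^*Z_{il}=q\,\Psi\,\partial_iX-\sum_l\partial_l\Psi\,\partial_i\db_lX,$$
and the last term is a null vector. By (G1) and Lemma \ref{l:primitive}$(3)$, it follows that
$\sum\partial_i^*\db_l^*Z_{il}=pq\,(X\Psi-D_X\Psi)$. Thus \eqref{e:pairing} gives
$$\langle V,X\Psi-D_X\Psi\rangle=0.$$
By linearity in $X$, the same holds when $X$ is a mixed variable.
Every Hermite polynomial of positive degree in that variable has the form $X\Psi-D_X\Psi$.
Hence $V$ is a limit of polynomials in the holomorphic variables and their conjugates.

Choose holomorphic variables $Q=(Q_1,\dots,Q_k)$, with $k\geq1$, such that $V$ is within $\varepsilon$ of
the closure of the polynomials in $Q,\bar Q$. Let $d_a$ be the degree of $Q_a$, and represent $Q_a$ by polynomials $Q_{j,a}\in\cP_{d_a}$.
The closure is a copy of $L^2(\C^k,\gamma)$. Let $U$ be the real function on $\C^k$ given by the projection of $V$ onto it.

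For a polynomial $\Psi(y,\bar y)$, the method of moments gives $\lim\|\Psi(Q_j)-W(Q_j)\|_1=\|\Psi-W\|_1$. So \eqref{e:transfer} yields
$$\lim\|u_j-W(Q_j)\|_1\leq\varepsilon+\|U-\Psi\|+\|\Psi-W\|_1.$$
Letting $\Psi\to U$ in $L^2(\gamma)$ proves $(2)$.

\emph{Step 3: $U$ is plurisubharmonic.}
From now on the indices $a,b$ refer to the coordinates $y$ of $\C^k$.
Let $\Psi(y,\bar y)\geq0$ be a polynomial, and take $Z_{il}=\Psi(Q)\,\partial_iQ_a\,\overline{\partial_lQ_b}$.
By parts $(2)$ and $(3)$ of Lemma \ref{l:primitive}, up to a null vector,
$$\sum_l\db_l^*Z_{il}=d_b\,(\db_b^*\Psi)(Q)\,\partial_iQ_a.$$
A second use of part $(3)$ gives $\sum\partial_i^*\db_l^*Z_{il}=d_ad_b\,(\partial_a^*\db_b^*\Psi)(Q)$.
Put $U_{a\bar b}(\Psi)=\langle U,\partial_a^*\db_b^*\Psi\rangle$. Then \eqref{e:pairing} becomes
\begin{equation}\label{e:Hessian}
d_ad_b\,U_{a\bar b}(\Psi)=\lim\E\Big[\Psi(Q_j)\sum_{i,l}(H_j)_{il}\,\overline{\partial_iQ_{j,a}}\,\partial_lQ_{j,b}\Big].
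\end{equation}
Therefore the matrix $(U_{a\bar b}(\Psi))$ is positive semidefinite.

This conclusion extends from nonnegative polynomials to nonnegative test functions.
Indeed, $U_{a\bar b}$ is continuous on the Gaussian Sobolev space $W^{2,2}(\gamma)$.
A real $g\in C_c^\infty$ is a limit of real polynomials in $W^{2,4}(\gamma)$, so $g^2$ is a limit of their squares in $W^{2,2}(\gamma)$.
A test function $\Psi\geq0$ is the limit of $(\chi\sqrt{\Psi+t})^2$ as $t\downarrow0$, where $\chi\in C_c^\infty$ equals one on its support.
For a test function, $U_{a\bar b}(\Psi)$ is the value of the distribution $\partial_a\db_bU$ on $\Psi\gamma$.
So $U$ has a plurisubharmonic representative.

\emph{Step 4: the growth of $U$.}
Let $G_j$ be the Gram matrix of the vectors $d_a^{-1/2}(\overline{\partial_iQ_{j,a}})_i$, for $a=1,\dots,k$.
By Lemma \ref{l:primitive}$(1)$, $G_j-\mathrm{Id}$ is null.
The sum of the values of the form $H_j$ on these vectors is at most $(1+\|G_j-\mathrm{Id}\|_{HS})\tr H_j$.
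By the Cauchy--Schwarz inequality and \eqref{e:trace},
$$\lim\E\big[\Psi(Q_j)\,\|G_j-\mathrm{Id}\|_{HS}\tr H_j\big]=0.$$
Lemma \ref{l:primitive}$(3)$ also gives $L(\Psi(Q))=\sum d_a(\partial_a^*\partial_a\Psi)(Q)$.
So for a polynomial $\Psi\geq0$, \eqref{e:Hessian} and \eqref{e:trace} give
$$\sum_ad_aU_{a\bar a}(\Psi)\leq\lim\E[\Psi(Q_j)\tr H_j]=\tfrac12\E\Psi-\sum_ad_a\langle U,\partial_a^*\partial_a\Psi\rangle.$$
As in Step 3, this extends to nonnegative test functions.
Since $\partial_a^*\partial_aU=y_a\partial_aU-\partial_a\db_aU$, the second derivatives cancel.
We find that the distribution $\sum d_ay_a\partial_aU$ is real and at most $\frac12$.
Hence $U(\zeta^{d_1}y_1,\dots,\zeta^{d_k}y_k)-\log|\zeta|$ is independent of $\arg\zeta$ and nonincreasing in $|\zeta|$.
This gives the inequality $(1)$ almost everywhere, and then everywhere because both sides are plurisubharmonic in $y$.
\end{proof}

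\subsection{Approximation of the limit}

Give the coordinate $y_a$ the degree $d_a$.

\begin{Lemma}\label{l:model}
Let $U$ be as in Proposition \ref{p:limit}. Then there are an integer $m\geq1$ and finitely many weighted homogeneous polynomials $p_l(y)$
of degree at most $m$, one of which is a nonzero constant, such that
$W=\frac1{2m}\log\sum|p_l|^2$ satisfies $\|U-W\|_1<\varepsilon$.
\end{Lemma}

\begin{proof}
For $(x,s)\in\C^k\times\C^*$, put
$$\tilde U(x,s)=U\big((x_1/s)^{d_1},\dots,(x_k/s)^{d_k}\big)+\log|s|.$$
By Proposition \ref{p:limit}$(1)$, $\tilde U$ is locally bounded above near $\{s=0\}$, so it extends to an element of $\cH_{k+1}$.
It is invariant under rotations of $s$, and under multiplication of $x_a$ by $d_a$-th roots of unity.
Apply Lemma \ref{l:Bergman} to $\tilde U$ in degree $q$, with a basis $(f_l)$ of joint eigenvectors of these symmetries.
With $d=d_1\cdots d_k$, we then have
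$$f_l(x,1)^d=p_l(x_1^{d_1},\dots,x_k^{d_k}),$$
where $p_l$ is weighted homogeneous of degree at most $qd$.

Put $U_q=\frac1{2q}\log\sum|p_l|^{2/d}$, so that $U_q(x_1^{d_1},\dots,x_k^{d_k})=\tilde U^{(q)}(x,1)$.
By Lemma \ref{l:Bergman} and homogeneity, $U_q\geq U$, and $U_q\to U$ almost everywhere along a subsequence.
The functions $\tilde U^{(q)}\in\cH_{k+1}$ are bounded in $L^1(\sigma)$, hence uniformly bounded above on the sphere.
So $U_q\leq\log(1+|y|)+O(1)$, and $U_q\to U$ in $L^1(\gamma)$ along the subsequence.

Finally, $U_q$ differs from $\frac1{2qd}\log\sum|p_l|^2$ by at most $\frac{(k+1)\log(q+1)}{2q}$.
Take $m=qd$ with $q$ large, and add a sufficiently small nonzero constant to the list of the $p_l$.
\end{proof}

\subsection{Proof of Theorem \ref{t:approx}}

By Lemma \ref{l:reduce}, it suffices to show that for each $\varepsilon>0$ there is $m_1$ such that
$$\min_{m\leq m_1}e_m(u)\leq2\varepsilon$$
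for all $n$ and all $u\in\cH_n$.
Suppose not. Then there are $u_j\in\cH_{n_j}$ with $e_m(u_j)>2\varepsilon$ for all $m\leq j$.
We may take $u_j$ smooth with $\E u_j=0$. Lemma \ref{l:Bergman} with $m=j$ shows that $n_j\to\infty$.

Take $Q_j$ and $U$ from Proposition \ref{p:limit}, and $m$, $p_l$ and $W$ from Lemma \ref{l:model}. The function
$$\varrho_j(z)=\sum_l|p_l(Q_j(z))|^2\big(|z|^2/n_j\big)^{m-\deg p_l}$$
is a nonzero sum of squared moduli of elements of $\cP_m$, and
$$\Big|\frac1{2m}\log\varrho_j-W(Q_j)\Big|\leq\frac12\Big|\log\frac{|z|^2}{n_j}\Big|.$$
The right-hand side tends to zero in $L^1(\gamma)$, because $n_j\to\infty$. Hence
$$\lim e_m(u_j)\leq\lim\|u_j-W(Q_j)\|_1\leq\varepsilon+\|U-W\|_1<2\varepsilon.$$
This contradicts the choice of the $u_j$. \qed

\section{Proof of Corollary \ref{c:local}}

\subsection{Blow-ups of a weight of Lelong number one}

We recall a standard fact.

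\begin{Lemma}\label{l:blowup}
If $\nu(u,0)=1$, then every sequence $r_j\to0$ has a subsequence along which $u_{r_j}$ converges,
in $L^1_{loc}(\C^n)$ and almost everywhere, to some $u_0\in\cH_n$.
\end{Lemma}

\begin{proof}
The function $\sup_{rB}u$ is convex in $\log r$, and its slope tends to one as $r\to0$.
So the supremum of $u(rz)-\sup_{rB}u$ over $tB$ tends to $\log t$ for each $t>0$.
Hence a subsequence converges to a plurisubharmonic function $v\not\equiv-\infty$ with $v\leq\log|z|$.
For each $z$, the function $v(\zeta z)-\log|\zeta|$ is subharmonic and bounded above on $\C^*$, so it is constant.
Thus $v\in\cH_n$, and we take $u_0=v-\int_Bv\,d\mu$.
\end{proof}

It suffices to prove the corollary for large $j$ along such a subsequence. Write $v_j=u_{r_j}$.
Part $(2)$ follows at once from Theorem \ref{t:approx} applied to $u_0$,
because a function which is homogeneous of degree zero has the same mean on $B$ as on $S$.

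\subsection{Correcting the polynomial}

For part $(1)$ we cut off along a level set of the weight, as in \cite{GZeff}.
Put $\eta=\theta/2$ and $c'=c+\eta$, so that $\lfloor c'\rfloor=\lfloor c\rfloor$.
Section 3 gives $P\in\cP_k$, with $k\leq c$ and $n+k>c'$, which satisfies \eqref{e:main} for $u_0$ and $c'$.
Normalize $\int_B|P|^2d\mu=1$.
We have $M(u_0)=\frac1{2n}>0$ and $\frac{n+k}{n+k-c'}\leq1+\frac{c'}\eta$. So polar coordinates give
$$\int_B|P|^2e^{-2c'u_0}d\mu\leq C_1,$$
where $C_1\geq1$ depends only on $c$. By H\"older's inequality, the same bound holds with $c$ in place of $c'$.

Choose $b>0$ with $v_j\leq b$ on $B$ for all large $j$.
Let $\chi:\mathbb{R}\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,-1]$, $\chi=1$ on $[0,\infty)$ and $|\chi'|\leq2$.
Let $\kappa(t)=\log(1+e^t)$, so that $\kappa''\geq\frac16$ on $[-1,0]$.
For $T>0$, apply Theorem \ref{t:Hormander} on $B$ with
$$\Phi=2cv_j+\eta\,\kappa(v_j+T),\quad\alpha=P\,\db\chi(v_j+T),\quad H=\frac{24}\eta|P|^2\,\mathbf{1}_{\{-T-1\leq v_j\leq-T\}}.$$
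We obtain $w_j$ such that $f_j=\chi(v_j+T)P-w_j$ is holomorphic and
$$\int_B|w_j|^2e^{-2cv_j}d\mu\leq\frac{24}\eta e^{\eta(T+b+1)}\int_{B\cap\{-T-1\leq v_j\leq-T\}}|P|^2e^{-2cv_j}d\mu.$$
The last integrand is bounded uniformly in $j$. So the upper limit of that integral is at most
$$\int_{B\cap\{u_0\leq-T\}}|P|^2e^{-2cu_0}d\mu\leq C_1e^{-2\eta T}.$$
Hence $\limsup_j\int_B|w_j|^2e^{-2cv_j}d\mu=O(e^{-\eta T})$. The same holds without the weight, since $v_j\leq b$.

By bounded convergence,
$$\limsup_j\int_B|\chi(v_j+T)P|^2e^{-2cv_j}d\mu\leq C_1,$$
and $\limsup_j\int_B|\chi(v_j+T)P-P|^2d\mu$ tends to zero as $T\to\infty$.
Fix $T$ sufficiently large. Then for all large $j$ we have
$\int_B|f_j-P|^2d\mu\leq\varepsilon$ and $\int_B|f_j|^2e^{-2cv_j}d\mu\leq2C_1$.
This proves part $(1)$ with $C'=2C_1$. \qed

\end{document}
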